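\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{para}[theorem]{}
\newcommand\HH{\mathbb H}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\cV{\mathcal V}
\newcommand\cA{\mathcal A}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\area{area}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\dv{div}
\DeclareMathOperator\Scal{Scal}

\title{The Margulis constant for hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The optimal Margulis number $0.7744\ldots$ of the Weeks manifold is a Margulis number for every orientable hyperbolic $3$-manifold, Haken or not. It is therefore the Margulis constant in dimension $3$, as conjectured by Goerner, Haraway, Hoffman and Trnkova.
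\end{abstract}

\maketitle

\section{Introduction}

Let $M=\HH^3/\Gamma$ be an orientable hyperbolic $3$-manifold. For $P\in\HH^3$ and $\gamma\in\Gamma$, put $d_P(\gamma)=\dist(P,\gamma\cdot P)$. A number $\mu>0$ is a \emph{Margulis number} for $M$ if two elements of $\Gamma$ commute whenever some point is moved less than $\mu$ by both of them. Let $\mu(M)$ be the supremum of these numbers. The \emph{Margulis constant} $\mu(3)$ is the infimum of $\mu(M)$ over all orientable $M$. It is the scale below which the thin part of every such manifold consists of tubes and cusps.

The best lower bound for $\mu(3)$ has been Meyerhoff's $0.104$ \cite{Me}. Culler and Shalen \cite{CS} obtained $0.286$ for Haken manifolds, and $0.292$ when $H_1(M;\mathbb Q)\neq0$ or $M$ is closed and contains a semi-fiber. Shalen \cite{Sh1} deduced that $0.29$ works with finitely many exceptions. The volumes of the exceptions were bounded in \cite{Sh2}, and their systoles in \cite{FPS}.

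In the other direction, Yarmola found that the Weeks manifold has $\mu\le0.776$ (see \cite[Theorem 1.5]{FPS}). Goerner, Haraway, Hoffman and Trnkova \cite{GHHT} computed its optimal Margulis number
$$\mu_W=0.77442660700998\ldots$$
and conjectured that $\mu(3)=\mu_W$ \cite[Conjecture 1.1.4]{GHHT}. We prove this conjecture.

\begin{theorem}\label{main}
The number $\mu_W$ is a Margulis number for every orientable hyperbolic $3$-manifold. Consequently $\mu(3)=\mu_W$.
\end{theorem}

The starting point is an upper bound for volume in terms of displacement.

\begin{theorem}\label{volume}
Let $\Gamma$ be a torsion-free Kleinian group generated by non-commuting elements $x$ and $y$. If $\max(d_P(x),d_P(y))\le d<\log3$ for some $P$, then
$$\vol\HH^3/\Gamma\le\pi\Big(2\tanh\frac d2-2d+\log\frac{e^d+1}{3-e^d}\Big).$$
\end{theorem}

\begin{remark}
For $d=0.29$ this gives $0.15$, where the method of \cite{Sh2} gives $52.78$. For $d=0.82$ it gives less than $2.01$. Orientable cusped manifolds have volume at least $2.0298$ \cite{CM}, so $0.82$ is a Margulis number for every non-compact orientable $M$. We do not determine the optimal constant within the class of cusped manifolds or of Haken manifolds.
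\end{remark}

Here is an outline of the argument. Let $M=\HH^3/\langle x,y\rangle$, and grow a metric ball about the image of $P$. As long as $x$ and $y$ satisfy no relation in the fundamental group of the ball, integral geometry bounds the area of its boundary. Once a relation appears, every complementary region carries an abelian group, and an isoperimetric inequality bounds the remaining volume. The idea of using a relation in this way is taken from Shalen \cite{Sh2}.

For $d=0.7745$ we obtain a volume bound which improves as the systole grows. We then drill out a shortest geodesic, following the strategy of \cite{Ag, GMM, Mi}. The increase in volume is small when the systole is small, and the two estimates together force the drilled manifold to be one of the ten smallest one-cusped manifolds. We list the relevant fillings of these by means of angle structures.

The proof depends on published computer-assisted results, notably those of \cite{GMT, GMM, Mi, MP, GHHT}, which are stated where they are used. It needs no new computer search: the numerical work consists of evaluating explicit functions at the points displayed.

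The area estimate is proved in Section \ref{areas}, and the complementary regions are studied in Section \ref{relations}. Section \ref{iso} contains the isoperimetric inequalities and the proof of Theorem \ref{volume}. Drilling is treated in Section \ref{drilling}, and filling in Sections \ref{angles} and \ref{fillings}. Theorem \ref{main} is proved in Section \ref{proof}.

We write $v_3=1.0149\ldots$ for the volume of the regular ideal tetrahedron and $\|N\|$ for simplicial volume. Manifolds are named as in the SnapPy census.

\section{Displacements and areas}\label{areas}

In Sections \ref{areas}--\ref{iso} we fix $\Gamma,x,y,P,d$ as in Theorem \ref{volume}. Put $M=\HH^3/\Gamma$ and $\tau=\tanh(d/2)<1/2$.

Let $B_r$ be the open ball of radius $r$ about $P$, and let $N_r$ be its image in $M$. Write $V(r)=\vol N_r$ and $A(r)=\area\partial N_r$. Then $A(r)$ is the area of the part of $\partial B_r$ lying in the Dirichlet domain centered at $P$. Hence $V(r)=\int_0^rA$, and $A(r)/\sinh^2r$ is non-increasing and at most $4\pi$.

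For $r>d/2$ the geodesic loops representing $x$ and $y$ lie in $N_r$. They define a homomorphism $\phi_r:F_2\to\pi_1(N_r)$ from the free group of rank $2$. Set
$$f(r)=2\pi\tau(1+\cosh2r)-\pi\sinh2r+2\pi(r-d),$$
so that
$$f'(r)=4\pi\sinh^2r\,(2\tau\coth r-1).$$
The numbers $f(d/2)$ and $f'(d/2)$ are the volume and boundary area of $B_{d/2}$. Note that $f'(r)<0$ for $r>r^*=\operatorname{artanh}2\tau$.

\begin{proposition}\label{crofton}
If $r>d/2$ and $\phi_r$ is injective, then $A(r)\le f'(r)$.
\end{proposition}

\begin{proof}
Write $B=B_r$, and let $\sigma\subset\HH^3$ be a geodesic segment. Form a finite graph $\mathcal G$ whose vertices are the $\gamma\in\Gamma$ for which $\gamma B$ meets $\sigma$. For $g\in\{x,y\}$, join $\gamma$ to $\gamma g$ if $\gamma(B\cap gB)$ meets $\sigma$.

We claim that $\mathcal G$ is a forest. A cycle $\gamma_0,\ldots,\gamma_n=\gamma_0$ spells a non-trivial reduced word $w\in F_2$. Choose $z_i\in\sigma\cap\gamma_{i-1}B\cap\gamma_iB$. The midpoint of $[\gamma_{i-1}P,\gamma_iP]$ also lies in $\gamma_{i-1}B\cap\gamma_iB$. Since the balls are convex, the polygon with vertices $\gamma_iP$ is homotopic in $\Gamma B$ to the polygon with vertices $z_i$. The latter lies in a single interval of $\sigma\cap\Gamma B$. Thus $\phi_r(w)=1$, a contradiction.

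Each vertex of $\mathcal G$ determines a component of $\sigma\cap\Gamma B$. Every component arises in this way, and adjacent vertices determine the same one. So the number of times that $\sigma$ enters $\Gamma B$ is at most the number of components of $\mathcal G$, which is the number of vertices minus the number of edges.

We integrate this inequality over the segments of length $T$, parametrized by the unit tangent bundle of $M$. By the Crofton--Santal\'o formula, the number of entries integrates to $\pi TA(r)$. For a bounded open convex set $K$, the number of $\gamma$ for which $\gamma K$ meets $\sigma$ integrates to $4\pi\vol K+\pi T\area\partial K$. Letting $T\to\infty$ gives
$$A(r)\le\area\partial B-\area\partial(B\cap xB)-\area\partial(B\cap yB).$$
Each lens $B\cap gB$ is bounded by two spherical caps, of total area
$$4\pi\sinh^2r\,\big(1-\tanh(d_P(g)/2)\coth r\big)\ge4\pi\sinh^2r\,(1-\tau\coth r).\qedhere$$
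\end{proof}

\section{Relations and complementary regions}\label{relations}

\begin{para}\label{euler}
We recall some consequences of Scott's core theorem. Let $H\ne1$ be a finitely generated subgroup of the fundamental group of an orientable aspherical $3$-manifold. Then $\chi(H)\le0$. If $H$ is generated by two elements and $\chi(H)<0$, then $H$ has a presentation of deficiency $2$, and so is free of rank $2$ by Magnus's theorem. If $H$ is a non-abelian Kleinian group of infinite covolume, then $\chi(H)<0$.

In particular, if $M$ had infinite volume then $\Gamma$ would be free on $x$ and $y$. Every $\phi_r$ would then be injective, contradicting Proposition \ref{crofton} for $r>r^*$. So $M$ has finite volume. (This reproves the $\log3$ theorem of \cite{CS0}.)
\end{para}

We say that a connected subset of $M$ \emph{carries} the image of its fundamental group in $\Gamma$.

\begin{proposition}\label{abelian}
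If $\phi_r$ is not injective, then each component of $M-\overline{N_r}$ carries an abelian group.
\end{proposition}

\begin{proof}
Suppose not. Then $M-\overline{N_r}$ contains a finite connected graph $Y$ carrying a non-abelian group. Let $E$ be obtained from $M$ by removing a thin neighborhood of $Y$ and small cusp neighborhoods, all disjoint from $N_r$. Since $Y$ does not lie in a ball, $E$ is irreducible.

Let $H$ be the image of $F_2$ in $\pi_1(E)$. It is torsion-free, maps onto $\Gamma$, and is not free of rank $2$. Hence $\chi(H)=0$ by \ref{euler}, and $H$ is freely indecomposable by Grushko's theorem.

Cut $E$ along a maximal family of disjoint, non-parallel, incompressible tori which are not boundary-parallel. Each of these tori bounds in $M$ a solid torus, a cusp neighborhood, or a region contained in a ball. This region carries an abelian group, so it does not contain $Y$. The first two cases are therefore impossible. Thus the tori carry the trivial group, and so do all the pieces except the piece $E_0$ adjacent to $Y$. By Thurston's hyperbolization theorem, $\pi_1(E_0)$ is a Kleinian group of infinite covolume, in which the groups of the boundary tori are maximal parabolic subgroups.

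Let $H$ act on the dual tree of the family. It fixes no vertex, since otherwise it would be conjugate to a non-abelian subgroup of $\pi_1(E_0)$ with $\chi=0$. The minimal subtree expresses $H$ as the fundamental group of a finite graph of finitely generated groups. The edge groups are non-trivial, hence isomorphic to $\ZZ$ or $\ZZ^2$. Thus $0=\chi(H)$ is the sum of the non-positive Euler characteristics of the vertex groups, and all of these vanish.

A vertex group coming from $E_0$ is therefore abelian. It contains a non-trivial edge group, so it lies in the group of one of the tori. Hence all the vertex groups map trivially to $\Gamma$, and $H\to\Gamma$ factors through a free quotient of $H$. This quotient is not cyclic, so $H$ is free of rank $2$, a contradiction.
\end{proof}

\section{Some isoperimetric inequalities}\label{iso}

For $\ell>0$ and $A\ge0$ define
$$\Phi_\ell(A)=\max\Big(\sqrt{\pi^2\ell^2+A^2/2}-\pi\ell,\ \frac{A^{3/2}}{6\sqrt\pi}\Big).$$
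This function is convex and non-increasing in $\ell$. It is convex and increasing in $A$ and vanishes at $0$, so it is superadditive in $A$. All regions in this section have piecewise analytic boundary.

The proof of the next lemma is modeled on the Ahlfors--Beurling estimate for the Cauchy transform.

\begin{lemma}\label{planar}
Let $h$ be the hyperbolic cosine of the distance to a point of $\HH^2$. Let $\Omega\subset\HH^2$ be a bounded region of area $a>0$, and put $m=\int_\Omega h$ and $p=\int_{\partial\Omega}h$. Then
$$p^2\ge(4\pi/a+2)m^2.$$
\end{lemma}

\begin{proof}
Put $k(s)=(2\pi\sinh s\cosh^2(s/2))^{-1}$. With $s=\dist(z,z')$, define a vector field
$$\xi(z)=\int_\Omega k(s)\,\nabla_zs\;dz'.$$
On $\Omega$ we have $\dv\xi=1-\int_\Omega k(s)\tanh(s/2)\,dz'$. Along geodesics $h''=h$, and hence
$$\langle\nabla h(z),\nabla_zs\rangle+\langle\nabla h(z'),\nabla_{z'}s\rangle=(h(z)+h(z'))\tanh(s/2).$$
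Symmetrizing in $z$ and $z'$ now gives $\int_\Omega\dv(h\xi)=m$. Therefore $m\le p\sup|\xi|$.

Fix $z$ and take polar coordinates $(s,\theta)$ at $z$, with $\theta$ measured from the direction $-\xi(z)$. Let $T(\theta)<1$ be the integral of $\frac12\cosh^{-2}(s/2)\,ds$ over the part of the ray $\theta$ lying in $\Omega$. For a given $T$, the integral of $\sinh s\,ds$ over this part is least when the part is an initial segment, and it then equals $2T^2/(1-T^2)$. So, integrating over $|\theta|\le\pi/2$, we have
$$\pi|\xi(z)|\le I:=\int T\cos\theta,\qquad \int\frac{T^2}{1-T^2}\le\frac a2.$$
Two applications of the Cauchy--Schwarz inequality give
$$I^2\le\frac a2\int(1-T^2)\cos^2\theta\le\frac a2\Big(\frac\pi2-\frac{I^2}\pi\Big).$$
Thus $(4\pi/a+2)|\xi(z)|^2\le1$.
\end{proof}

\begin{proposition}\label{regions}
Let $W\subset M$ be a connected region with compact boundary which carries an abelian group. Put $w=\vol W$ and $A=\area\partial W$. Then $w\le A/2$. If $M$ is closed and has systole $\ell$, then $w\le\Phi_\ell(A)$.
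\end{proposition}

\begin{proof}
If $W$ carries $C$, then it lifts homeomorphically to $\HH^3/C$. There is a $C$-invariant vector field of norm at most $1$ and divergence $2$. If $C$ is parabolic or trivial we take the gradient of a Busemann function. If $C$ is loxodromic we take $\tanh\rho\,\partial_\rho$, where $\rho$ is the distance to the axis. The flux through a cusp cross-section tends to $0$ as the cross-section recedes, so the divergence theorem gives $2w\le A$.

Now let $M$ be closed. If $C=1$, then $A^3\ge36\pi w^2$ by the isoperimetric inequality in $\HH^3$. Otherwise $C$ is generated by an element of translation length $\lambda\ge\ell$. Write the metric of $\HH^3$ as $g_{\HH^2}+h^2dt^2$, with $h=\cosh\rho$. Let $a(t),m(t),p(t)$ be the quantities of Lemma \ref{planar} for the slice of $W$ at $t\in\RR/\lambda\ZZ$.

If $\nu$ is the normal velocity of the boundary of the slice and $ds$ is its arc length, the area element of $\partial W$ is $\sqrt{h^2+\nu^2}\,ds\,dt$. By Minkowski's inequality and Lemma \ref{planar},
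$$A\ge\int\sqrt{p^2+a'^2}\,dt\ge\sqrt{2w^2+A_0^2},\qquad A_0=\int\sqrt{4\pi m^2/a+a'^2}\,dt.$$
Here we have used $w=\int m\,dt$.

Reparametrize by $du=(m/a)\,dt$, reading $m/a$ as $1$ on empty slices. The new period $L$ is at least $\lambda$, and
$$w=\int a\,du,\qquad A_0=\int\sqrt{4\pi a+(da/du)^2}\,du.$$
These are the volume and boundary area of a solid of revolution in the flat manifold $\RR^2\times(\RR/L\ZZ)$. Isoperimetric regions in that manifold are round balls or round tubes \cite{PR, HPRR}. So $A_0^2\ge4\pi Lw$ or $A_0^3\ge36\pi w^2$. In either case $w\le\Phi_\ell(A)$.
\end{proof}

\begin{proposition}\label{bounds}
There is an $r_0\in[d/2,r^*]$ with $\vol M\le f(r_0)+f'(r_0)/2$. If $M$ is closed and has systole $\ell$, then also $\vol M\le f(r_0)+\Phi_\ell(f'(r_0))$.
\end{proposition}

\begin{proof}
Let $r_0$ be the infimum of the $r>d/2$ for which $\phi_r$ is not injective. By Proposition \ref{crofton} we have $r_0\le r^*$, and $A\le f'$ on $(d/2,r_0)$. Thus $V(r_0)\le f(r_0)$. Since $A(r)/\sinh^2r$ is non-increasing and at most $4\pi$, we also have $\limsup_{r\downarrow r_0}A(r)\le f'(r_0)$.

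For $r>r_0$, apply Propositions \ref{abelian} and \ref{regions} to each component of $M-\overline{N_r}$. Add the resulting inequalities, using superadditivity, and let $r\downarrow r_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
We have
$$f+f'/2=2\pi\tau(1+e^{2r})-\pi(e^{2r}-1)+2\pi(r-d).$$
This is largest when $e^{2r}=1/(1-2\tau)=(e^d+1)/(3-e^d)$, and its value there is the stated bound.
\end{proof}

\section{Drilling}\label{drilling}

The complement of a simple closed geodesic in a closed orientable hyperbolic $3$-manifold has a complete hyperbolic metric of finite volume (see \cite{Ag}). The following estimate refines that of Agol and Dunfield \cite[Theorem 10.1]{AST}. We attach a cusp as they do, but bound the scalar curvature in an integral norm. Bounds which are linear in the length have also been proved recently by Viaggi \cite{Vi}; we need the explicit constant.

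\begin{proposition}\label{drill}
Let $c$ be a simple closed geodesic of length $\ell$ in a closed orientable hyperbolic $3$-manifold $M$. If the tube radius of $c$ exceeds $R=(\log3)/2$, then
$$\vol(M-c)\le\vol M+\frac{17\pi}{24}\,\ell.$$
\end{proposition}

\begin{proof}
By Perelman's work, a closed orientable Riemannian $3$-manifold $N$ with $\Scal\ge-6$ has volume at least $v_3\|N\|$ (see \cite{AST}). It follows that every metric on $N$ satisfies
\begin{equation}\label{yamabe}
v_3\|N\|\le\int_N(\Scal_-/6)^{3/2},
\end{equation}
where $\Scal_-$ denotes the negative part. Indeed, the conformal class contains a Yamabe metric of unit volume. By H\"older's inequality, its constant scalar curvature is at least $-\|\Scal_-\|_{3/2}$. Rescaling this metric gives \eqref{yamabe}.

For a metric $d\rho^2+f_1(\rho)^2du_1^2+f_2(\rho)^2du_2^2$, put $H=(\log f_1f_2)'$ and $S=(\log (f_1/f_2))'$. Then
$$\Scal=-2H'-\tfrac32H^2-\tfrac12S^2.$$
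The tube about $c$ has this form, with $H=2\coth2\rho$. Put $\kappa=\coth2R=5/4$.

Keep the metric of $M$ outside the tube of radius $R$, and continue it to $\rho<R$ as follows. Take $S=0$ throughout. Take $H=2\kappa$ on $[R-L,R]$, let $H$ fall linearly to $0$ over the next unit interval, and end with a product collar. Now $H$ is Lipschitz and $S$ is bounded, and $S'$ does not occur in $\Scal$. So smoothing $H$ and $S$ changes the integral in \eqref{yamabe} arbitrarily little.

The double of the resulting manifold has $v_3\|N\|=2\vol(M-c)$. The removed tube has volume $\pi\ell\sinh^2R=\pi\ell/3$ and boundary area $\pi\ell\sinh2R=4\pi\ell/3$. Letting $L\to\infty$ in \eqref{yamabe}, we obtain
$$\vol(M-c)\le\vol M-\frac{\pi\ell}3+\kappa^3\cdot\frac1{2\kappa}\cdot\frac{4\pi\ell}3=\vol M+\frac{17\pi}{24}\ell.\qedhere$$
\end{proof}

\section{Angle structures}\label{angles}

\begin{para}\label{ten}
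By \cite{GMM} and \cite[Theorem 1.2]{Mi}, the orientable one-cusped hyperbolic $3$-manifolds of volume at most $2.848$ are the ten listed in Table \ref{data}. The first two have volume $2.0298\ldots$, and the others have volume greater than $2.5689$.

Each has an ideal triangulation by tetrahedra $\Delta_+,\Delta_-$ and, except for the first two, a third tetrahedron $\Delta_0$. The table records the face pairings in Burton's encoding \cite{Bu}, not always with the canonical labeling. For m003 and m004 we use the standard triangulations.

Assign real dihedral angles to each tetrahedron, equal on opposite edges and with sum $\pi$. The angles of $\Delta_\pm$, listed in the same cyclic order, can be written as
$$\Big(X\pm\frac{s+t}2,\ \ Y\pm\frac{s-t}2,\ \ Z\mp s\Big),\qquad X+Y+Z=\pi.$$
The remaining columns are read off from the face pairings, for a suitable naming of tetrahedra and edges. The third column expresses the condition that the angle sum at every edge is $2\pi$. The angular holonomies of the peripheral classes are the functions $ms+nt$, where $(m,n)$ runs over the sublattice of $\ZZ^2$ in the last column. We identify slopes with the primitive vectors of this sublattice, up to sign.

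For example, the three edges of m006 give
$$2\beta+2Z=\alpha+2X+2Z=\alpha+2\gamma+2X+4Y=2\pi,$$
where $\alpha,\beta,\gamma$ are the angles of $\Delta_0$.
\end{para}

\begin{table}[ht]
\begin{tabular}{llll}
&face pairings&angles of $\Delta_0$&lattice\\ \hline
m003&&none; $X=Y$&$m\equiv n\bmod 2$\\
m004&&none; $X=Y$&$n$ even\\
m006&\texttt{dLQacccjnjs}&$X+Y,\ 2Y,\ Z-2Y$&$m\equiv n\bmod 2$\\
m007&\texttt{dLQbccchhnj}&$X+Y,\ 2Y,\ Z-2Y$&$m$ even\\
m009&\texttt{dLQbccchhfo}&$X+Y,\ X-Y,\ \pi-2X$&$n$ even\\
m010&\texttt{dLQbccchhsj}&$X+Y,\ X-Y,\ \pi-2X$&$m$ even\\
m011&\texttt{dLQacccnnbk}&$X+Y,\ 2Z-2Y,\ 2Y-Z$&$m\equiv n\bmod 2$\\
m015&\texttt{dLQbcccdero}&$Z,\ 2X,\ Y-X$&$n$ even\\
m016&\texttt{dLQacccjsnk}&$Z,\ 2X,\ Y-X$&$m\equiv n\bmod 2$\\
m017&\texttt{dLQacccnnbs}&$Z,\ 2X,\ Y-X$&$m\equiv n\bmod 2$
\end{tabular}
\medskip
\caption{}\label{data}
\end{table}

\begin{para}\label{three}
When there are three tetrahedra, the table shows the following.
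\begin{enumerate}
\item[(a)] For fixed $(s,t)$, the angles of any one tetrahedron determine $(X,Y)$.
\item[(b)] The angles of any two tetrahedra determine $(X,Y,s,t)$.
\item[(c)] If two tetrahedra have positive angles, then $X,Y,Z<\pi$, and every angle of the third is less than $2\pi$.
\end{enumerate}

Let $\Lambda(\theta)=-\int_0^\theta\log|2\sin u|\,du$, and let $\cV$ be the sum of the values of $\Lambda$ at all six or nine angles. A tetrahedron with non-negative angles contributes at most $v_3$, and contributes $0$ if an angle vanishes. Its contribution is concave, with negative definite Hessian where the angles are positive.

Angles $(\alpha,\beta,\gamma)$ whose sines have the same sign determine a shape parameter $z=e^{i\alpha}\sin\beta/\sin\gamma$, of signed volume $\Lambda(\alpha)+\Lambda(\beta)+\Lambda(\gamma)$. We write $x_\pm=1-1/y_\pm$, $y_\pm$ and $z_\pm=1/(1-y_\pm)$ for the three shape parameters of $\Delta_\pm$, in the order of the angles above.
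\end{para}

\begin{lemma}\label{rep}
Let $N$ be one of the ten manifolds. Suppose that shapes in $\mathbb C-\{0,1\}$, with $y_+\ne y_-$, solve the edge equations and give derivative of holonomy $1$ along the slope $(m,n)$. Then their total signed volume is at most $v_3\|N(m,n)\|$.
\end{lemma}

\begin{proof}
The peripheral classes $(2,2)$ and $(2,-2)$ have derivatives of holonomy $(x_+/x_-)^2$ and $(y_+/y_-)^2$. These cannot both be $1$ when $y_+\neq y_-$. The peripheral holonomy is abelian, so it contains no parabolic, and the slope has trivial holonomy. We thus obtain a representation of $\pi_1(N(m,n))$. Its volume is the total signed volume \cite{Du, Fr}, and the volume of any representation is at most $v_3\|N(m,n)\|$.
\end{proof}

The next result is a special case of the Dehn filling analogue of Casson's conjecture on volumes of angle structures (see \cite[Section 6]{FG}).

\begin{proposition}\label{casson}
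Let $N$ be one of the ten manifolds. Let $(X,Y,s,t)$ be a solution of the angle equations at which all angles are non-negative and $\cV>v_3$. Then $v_3\|N(m,n)\|\ge\cV$ for every slope with $|ms+nt|\ge2\pi$.
\end{proposition}

\begin{proof}
The function $\cV$ is concave and is even in $(s,t)$. So scaling $(s,t)$ by a factor in $[-1,1]$ does not decrease it. We may therefore assume that our point lies in the affine space $\cA$ of solutions with $ms+nt=2\pi$. We may also assume that it maximizes $\cV$ among the points of $\cA$ with non-negative angles. Call the maximum $V_0$.

We use the Casson--Rivin computation \cite{FG}. For each edge, and for the slope, there is a direction in $\cA$ along which the derivative of $\cV$ is the logarithm of the modulus of the corresponding product of shapes. This computation uses only the formula for $\Lambda'$, so it is also valid for negatively oriented tetrahedra. Thus a critical point of $\cV$ on $\cA$ solves the equations of Lemma \ref{rep}. If at most one tetrahedron fails to have positive angles, then $y_+\ne y_-$, because $(s,t)\ne0$. It is therefore enough to find such a critical point with $\cV\ge V_0$.

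If all angles are positive at the maximum, we are done. Otherwise, since $V_0>v_3$, there are three tetrahedra and exactly one of them, $\Delta$, has a zero angle. By \ref{three}(a), any two angles of $\Delta$ are part of an affine coordinate system on the $3$-dimensional space $\cA$. Since $\Lambda'(0)=+\infty$, maximality implies that two angles $\alpha,\beta$ of $\Delta$ vanish.

Let $G(\alpha,\beta)$ be the maximum, over the remaining coordinate, of the total volume of the other two tetrahedra, subject to their angles being non-negative. Where $G>v_3$, this maximum is attained at positive angles, and by \ref{three}(b) the function $G$ is smooth and strictly concave there. Put
$$F=G+\Lambda(\alpha)+\Lambda(\beta)-\Lambda(\alpha+\beta).$$
Critical points of $F$ give critical points of $\cV$. In terms of the shape $z$ of $\Delta$, the equations for a critical point are
\begin{equation}\label{crit}
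\partial G/\partial\alpha=\log|1-z|,\qquad \partial G/\partial\beta=\log|z|.
\end{equation}

Let $(g_1,g_2)=\nabla G(0,0)$. For $0\le\lambda\le1$, the derivative of $F$ at the origin in the direction $\pm(\lambda,1-\lambda)$ is
$$\pm\big(\lambda g_1+(1-\lambda)g_2-\lambda\log\lambda-(1-\lambda)\log(1-\lambda)\big).$$
The maximum over $\lambda$ of the expression in parentheses is $\log(e^{g_1}+e^{g_2})$. So $e^{g_1}+e^{g_2}\le1$. If equality holds, then the flat shape $z=e^{g_2}$ satisfies \eqref{crit}, and we have a solution of volume $V_0$.

Suppose that the inequality is strict. Then $F>V_0$ on a short segment joining the two negative half-axes. We apply a mountain pass argument in the compact set
$$Q=\{\alpha\le0,\ \beta\le0,\ G\ge V_0\}.$$
By \ref{three}(c) we have $\alpha+\beta>-\pi$ on $Q$. Hence $\Delta$ is negatively oriented at the points of $Q$ off the axes, and $F\le G$ on $Q$.

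Among the compact connected sets $J\subset Q$ meeting both axes, choose one for which $F_0=\min_JF$ is largest. This is possible by compactness in the Hausdorff metric. We have $F_0>V_0$, so $J$ misses the origin and has more than one point. We claim that some point of $J\cap F^{-1}(F_0)$ off the axes is critical for $F$, which will complete the proof.

Suppose not, and consider a point of $J\cap F^{-1}(F_0)$ on the axis $\alpha=0$. Near this point $\partial F/\partial\beta$ is continuous, and $\partial F/\partial\alpha\to+\infty$ as $\alpha\uparrow0$. On the axis, $F=G$ is strictly concave. If $\partial F/\partial\beta$ vanished at the point, it would therefore be a strict local maximum of $F$ on the quadrant. This is impossible, because $J$ is connected and $F\ge F_0$ on $J$. The other axis is treated in the same way.

Thus near each point of $J\cap F^{-1}(F_0)$ there is a constant direction in which $F$ increases, and at points of an axis this direction can be taken along the axis. Patch these directions together by a partition of unity. Flowing $J$ for a short time then increases $\min_JF$, a contradiction.
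\end{proof}

\section{Small Dehn fillings}\label{fillings}

\begin{para}\label{magic}
Let $\mathcal N$ be the complement of the three-component chain link. Martelli and Petronio \cite[Theorem 1.3]{MP} list the non-hyperbolic fillings of $\mathcal N$. All of them are graph manifolds or connected sums of such, and so have simplicial volume $0$.

In their coordinates m003 is $\mathcal N(1,-4)$, which has $8$ exceptional slopes, and m004 is $\mathcal N(1,2)$, which has $10$. The other eight manifolds, with their numbers $e$ of exceptional slopes, appear in Table \ref{count}. The Weeks manifold is $\mathcal N(1,-4,-\frac32)$, the Meyerhoff manifold m003$(-2,3)$ is $\mathcal N(1,-4,2)=\mathcal N(1,-4,\frac12)$, and Vol3 is $\mathcal N(1,-5,-\frac12)$. These three have volume at most $v_3$.

Let $\mathcal S$ be the following set of manifolds from the closed census:
\begin{gather*}
\text{m003}(-3,1),\ \text{m003}(-2,3),\ \text{m003}(-4,3),\ \text{m003}(-3,4),\ \text{m003}(-4,1),\\
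\text{m004}(6,1),\ \text{m004}(7,1),\ \text{m004}(1,2),\ \text{m004}(3,2),\ \text{m004}(5,2).
\end{gather*}
The first of these is the Weeks manifold.
\end{para}

In this section angles are given in degrees. For reference, the values of $\Lambda$ at $5,10,\ldots,85$ are
\begin{gather*}
.2396,\ .3585,\ .4322,\ .4769,\ .5004,\ .5075,\ .5013,\ .4842,\ .4580,\\
.4241,\ .3839,\ .3383,\ .2883,\ .2348,\ .1785,\ .1201,\ .0604,
\end{gather*}
and $\Lambda(180-\theta)=-\Lambda(\theta)$.

\begin{proposition}\label{fill2}
Every hyperbolic filling of \textup{m003} or \textup{m004} of volume less than $1.5$ belongs to $\mathcal S$.
\end{proposition}

\begin{proof}
Take $X=Y=60$, and let $(s,t)$ be $(36,\pm36)$ or $(0,72)$. Both tetrahedra then have angles $24,60,96$, so $\cV=1.526\ldots$. By Proposition \ref{casson} we need only consider slopes with $|m|+|n|\le9$ and $|n|\le4$.

Both manifolds have an orientation-reversing symmetry acting by $(m,n)\mapsto(m,-n)$. The census slope $(p,q)$ is $(m,n)=(2p+q,q)$ for m003, and $(m,n)=(p,2q)$ for m004.

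For m003 there remain $18$ slopes. They are the $8$ exceptional slopes, the five slopes listed in $\mathcal S$, and the mirror images of these five. For m004 there remain $22$. They are the $10$ exceptional slopes, the five listed in $\mathcal S$, the slope $(p,q)=(5,1)$, and the mirror images of these six. The filling m004$(5,1)$ is the Meyerhoff manifold.
\end{proof}

\begin{proposition}\label{fill3}
Every hyperbolic filling of one of the other eight manifolds of volume less than $1.2$ is the Weeks manifold, the Meyerhoff manifold or \textup{Vol3}.
\end{proposition}

\begin{proof}
Call a slope on $N$ \emph{small} if $v_3\|N(m,n)\|<1.2$. We bound the number of small slopes by applying Proposition \ref{casson} at the points of Table \ref{points}.

\begin{table}[ht]
\small
\begin{tabular}{llllll}
&$(s,t)$&$\Delta_+$&$\Delta_-$&$\Delta_0$&$\cV>$\\ \hline
m006, m007&$(75,75)$&$155,20,5$&$5,20,155$&$100,40,40$&$1.28$\\
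&$(65,-35)$&$30,100,50$&$0,0,180$&$65,100,15$&$1.41$\\
&$(20,80)$&$110,5,65$&$10,65,105$&$95,70,15$&$1.36$\\
&$(60,100)$&$180,0,0$&$20,40,120$&$120,40,20$&$1.24$\\ \hline
m009, m010&$(80,60)$&$145,30,5$&$5,10,165$&$95,55,30$&$1.24$\\
&$(0,120)$&$140,5,35$&$20,125,35$&$145,15,20$&$1.25$\\
&$(80,20)$&$100,60,20$&$0,0,180$&$80,20,80$&$1.41$\\ \hline
m011&$(60,-60)$&$30,130,20$&$30,10,140$&$100,20,60$&$1.63$\\
&$(60,60)$&$125,45,10$&$5,45,130$&$110,50,20$&$1.37$\\
&$(30,110)$&$150,5,25$&$10,85,85$&$125,20,35$&$1.30$\\ \hline
m015--m017&$(75,-5)$&$75,95,10$&$5,15,160$&$85,80,15$&$1.28$\\
&$(80,-60)$&$30,145,5$&$10,5,165$&$85,40,55$&$1.34$\\
&$(0,120)$&$125,25,30$&$5,145,30$&$30,130,20$&$1.42$
\end{tabular}
\medskip
\caption{}\label{points}
\end{table}

A small slope must satisfy $|ms+nt|<360$ at each of the points given for its manifold. The slopes satisfying these inequalities are listed in Table \ref{count}.

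\begin{table}[ht]
\small
\begin{tabular}{lllll}
&&remaining slopes $(m,n)$&$e$&small filling\\ \hline
m006&$\mathcal N(1,-\frac32)$&$(0,2),(2,0),(1,\pm1),(3,\pm1),(1,-3),(2,-4),(4,-2)^*$&7&Weeks\\
m007&$\mathcal N(1,-\frac12)$&$(0,1),(4,-1)^*$, and $(2,n)$ for $-4\le n\le2$&7&Vol3\\
m009&$\mathcal N(1,3)$&$(1,0)$, and $(m,2)$ for $-4\le m\le2$&8&\\
m010&$\mathcal N(1,-5)$&$(2,0),(0,1),(\pm2,1),(\pm2,2),(-4,1)$&6&Vol3\\
m011&$\mathcal N(-4,2)$&$(0,2),(2,0),(1,\pm1),(3,\pm1),(1,-3)$&6&Meyerhoff\\
m015&$\mathcal N(1,\frac12)$&$(1,0),(2,-2)^*$, and $(m,2)$ for $-1\le m\le4$&6&Meyerhoff\\
m016&$\mathcal N(-4,-\frac52)$&$(0,2),(2,0),(1,\pm1),(3,\pm1),(4,2)$&7&\\
m017&$\mathcal N(1,-\frac52)$&$(0,2),(2,0),(1,\pm1),(3,\pm1),(4,2)$&7&
\end{tabular}
\medskip
\caption{}\label{count}
\end{table}

We show that the three starred slopes are not small by solving their equations directly.

For m006 and m007, let $b$ be the shape of $\Delta_0$ at the angle $2Y$. The edge equations are $y_+y_-=b$ and $z_+z_-=(1-b)^2$, so that
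$$y_++y_-=1+b-(1-b)^{-2}.$$
The slope $(4,-2)$ on m006 imposes $x_+y_+^3=x_-y_-^3$. This holds when
$$b^3-2b^2+2b-2=0,\qquad b\approx0.2282+1.1151i.$$
The slope $(4,-1)$ on m007 imposes $z_-^3y_+=-(1-b)^3y_-$. This holds when
$$(1-b)^5-(1-b)^3+2(1-b)^2-1=0,\qquad b\approx0.3437+0.9826i.$$

For m015, let $b$ be the shape of $\Delta_0$ at the angle $2X$. The edge equations are $x_+x_-=b$ and $z_+z_-=(1-b)^{-2}$. The slope $(2,-2)$ imposes $y_+^2=y_-^2$. All three equations hold when
$$y_+=-y_-,\qquad y_\pm^2=1/(1-b),\qquad (b-1)^3=b,\qquad b\approx0.3376+0.5623i.$$

The approximate angles and volumes of these solutions are as follows.
\begin{center}
\small
\begin{tabular}{lllll}
&$\Delta_+$&$\Delta_-$&$\Delta_0$&$\cV$\\ \hline
m006&$52.5,\ 87.1,\ 40.4$&$-20.3,\ -8.6,\ 209.0$&$55.3,\ 78.4,\ 46.3$&$1.59$\\
m007&$61.5,\ 83.0,\ 35.5$&$-19.7,\ -12.3,\ 212.0$&$56.3,\ 70.7,\ 53.0$&$1.54$\\
m015&$-9.7,\ 200.2,\ -10.4$&$68.7,\ 20.2,\ 91.1$&$40.3,\ 59.0,\ 80.7$&$1.41$
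\end{tabular}
\end{center}
By Lemma \ref{rep}, the starred slopes are not small.

So the eight manifolds have at most $8,8,8,7,7,7,7,7$ small slopes respectively. By \ref{magic}, the $e$ exceptional slopes are small, and so is a slope giving the filling in the last column of Table \ref{count}. In every row these already attain the upper bound, so there are no others.
\end{proof}

\section{Proof of the main theorem}\label{proof}

\begin{para}\label{inputs}
We use two more published results.
\begin{enumerate}
\item A shortest geodesic in a closed orientable hyperbolic $3$-manifold has tube radius greater than $(\log3)/2$, unless its length exceeds $1.059$ or the manifold is Vol3. The systole of Vol3 is $0.8314\ldots$. See \cite{GMT}, and \cite[Theorem 3.1]{Ag} for this formulation.
\item Every manifold $M$ in the orientable closed census, other than Vol3, satisfies $\mu(M)\ge\mu_W$ \cite[Theorem 1.1.2]{GHHT}. We need this only for $M\in\mathcal S$.
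\end{enumerate}
\end{para}

\begin{lemma}\label{numbers}
Let $d=0.7745$, and put
$$U(\ell)=\max_{d/2\le r\le r^*}\big(f(r)+\Phi_\ell(f'(r))\big).$$
Then $U$ is convex and non-increasing, and the following upper bounds hold.
\begin{center}
\begin{tabular}{l|llll}
$\ell$&$0.16$&$0.25$&$0.63$&$0.7745$\\ \hline
$U(\ell)$&$1.622$&$1.466$&$1.158$&$1.117$\\
$U(\ell)+17\pi\ell/24$&$1.978$&$2.022$&$2.560$&$2.841$
\end{tabular}
\end{center}
\end{lemma}

\begin{proof}
Convexity and monotonicity are inherited from $\Phi_\ell$. We treat the two terms in the definition of $\Phi_\ell$ separately. In each case the function to be maximized has derivative $f'\cdot(1+f''/D)$, where
$$D=2\sqrt{\pi^2\ell^2+f'^2/2}\qquad\text{or}\qquad D=4\sqrt{\pi f'}$$
respectively. We have
$$f''^2=4(2\pi-f')^2-16\pi^2(1-4\tau^2),\qquad f'''=4f'-8\pi<0.$$
The derivative is positive while $f''\ge0$. After that, $|f''|$ increases and $D$ decreases. So the maximum occurs where $f''=-D$. Solving, we find that $f''<0$ and
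$$f'=2\pi\Big(2-\sqrt{4-8\tau^2+\ell^2/2}\Big)\qquad\text{or}\qquad f'=4\pi\big(1-\sqrt{1-\tau^2}\big)$$
respectively. Here $\tau=0.368987\ldots$.

For the four values of $\ell$, the first term has its maximum at $r\approx0.6334$, $0.6452$, $0.7263$, $0.7634$. The values there are approximately $1.6211$, $1.4651$, $1.1571$, $1.1168$. The second term has its maximum at $r\approx0.8344$, with value less than $1.105$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $x$ and $y$ are non-commuting elements of a torsion-free Kleinian group, and that $\max(d_P(x),d_P(y))<\mu_W$ for some $P$. Put $M=\HH^3/\langle x,y\rangle$, so that $\mu(M)<\mu_W$. By \ref{inputs}(2), it suffices to prove that $M\in\mathcal S$.

Theorem \ref{volume} with $d=0.7745$ gives $\vol M<1.66$. Hence $M$ is closed, by \cite{CM}. Let $c$ be a shortest geodesic in $M$, and let $\ell$ be its length. Then $\ell\le d_P(x)<0.7745$. By \ref{inputs}(1), $M$ is not Vol3 and $c$ has tube radius greater than $(\log3)/2$. Propositions \ref{bounds} and \ref{drill} now give
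$$\vol M\le U(\ell),\qquad\vol(M-c)\le\min(1.66,U(\ell))+\frac{17\pi}{24}\ell.$$

If $\ell\le0.16$, then $\vol(M-c)<2.017$. If $0.16\le\ell\le0.25$, then $\vol(M-c)\le2.022$, by Lemma \ref{numbers} and convexity. Both are impossible by \ref{ten}. Thus $\ell>0.25$, and Lemma \ref{numbers} gives
$$\vol M\le1.466,\qquad\vol(M-c)\le2.841.$$
By \ref{ten}, $M$ is a Dehn filling of one of the ten manifolds of Table \ref{data}, namely $M-c$.

If $M-c$ is m003 or m004, then $M\in\mathcal S$ by Proposition \ref{fill2}. Otherwise $\vol(M-c)>2.5689$. Convexity then excludes $0.25\le\ell\le0.63$, and so $\vol M\le U(0.63)<1.2$. By Proposition \ref{fill3}, $M$ is the Weeks manifold or the Meyerhoff manifold, and again $M\in\mathcal S$.

Thus $\mu_W$ is a Margulis number for every orientable hyperbolic $3$-manifold. No larger number is a Margulis number for the Weeks manifold, so $\mu(3)=\mu_W$.
\end{proof}

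\begin{thebibliography}{99}

\bibitem{Ag} I. Agol, \emph{Volume change under drilling}, Geom. Topol. 6 (2002).

\bibitem{AST} I. Agol, P. Storm and W. Thurston, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, with an appendix by N. Dunfield, J. Amer. Math. Soc. 20 (2007).

\bibitem{Bu} B. Burton, \emph{Simplification paths in the Pachner graphs of closed orientable 3-manifold triangulations}, arXiv:1110.6080.

\bibitem{CM} C. Cao and G. R. Meyerhoff, \emph{The orientable cusped hyperbolic 3-manifolds of minimum volume}, Invent. Math. 146 (2001).

\bibitem{CS0} M. Culler and P. B. Shalen, \emph{Paradoxical decompositions, 2-generator Kleinian groups, and volumes of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 5 (1992).

\bibitem{CS} M. Culler and P. B. Shalen, \emph{Margulis numbers for Haken manifolds}, Israel J. Math. 190 (2012).

\bibitem{Du} N. Dunfield, \emph{Cyclic surgery, degrees of maps of character curves, and volume rigidity for hyperbolic manifolds}, Invent. Math. 136 (1999).

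\bibitem{Fr} S. Francaviglia, \emph{Hyperbolic volume of representations of fundamental groups of cusped 3-manifolds}, Int. Math. Res. Not. (2004).

\bibitem{FG} D. Futer and F. Gu\'eritaud, \emph{From angled triangulations to hyperbolic structures}, Contemp. Math. 541 (2011).

\bibitem{FPS} D. Futer, J. Purcell and S. Schleimer, \emph{Effective bilipschitz bounds on drilling and filling}, Geom. Topol. 26 (2022).

\bibitem{GMM} D. Gabai, R. Meyerhoff and P. Milley, \emph{Minimum volume cusped hyperbolic three-manifolds}, J. Amer. Math. Soc. 22 (2009).

\bibitem{GMT} D. Gabai, G. R. Meyerhoff and N. Thurston, \emph{Homotopy hyperbolic 3-manifolds are hyperbolic}, Ann. of Math. 157 (2003).

\bibitem{GHHT} M. Goerner, R. Haraway, N. Hoffman and M. Trnkova, \emph{Verified length spectrum and Margulis number for hyperbolic 3-manifolds}, arXiv:2609.26663.

\bibitem{HPRR} L. Hauswirth, J. P\'erez, P. Romon and A. Ros, \emph{The periodic isoperimetric problem}, Trans. Amer. Math. Soc. 356 (2004).

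\bibitem{MP} B. Martelli and C. Petronio, \emph{Dehn filling of the ``magic'' 3-manifold}, Comm. Anal. Geom. 14 (2006).

\bibitem{Me} R. Meyerhoff, \emph{A lower bound for the volume of hyperbolic 3-manifolds}, Canad. J. Math. 39 (1987).

\bibitem{Mi} P. Milley, \emph{Minimum volume hyperbolic 3-manifolds}, J. Topol. 2 (2009).

\bibitem{PR} R. Pedrosa and M. Ritor\'e, \emph{Isoperimetric domains in the Riemannian product of a circle with a simply connected space form and applications to free boundary problems}, Indiana Univ. Math. J. 48 (1999).

\bibitem{Sh1} P. B. Shalen, \emph{A generic Margulis number for hyperbolic 3-manifolds}, arXiv:1008.4081.

\bibitem{Sh2} P. B. Shalen, \emph{Small optimal Margulis numbers force upper volume bounds}, arXiv:1010.2736.

\bibitem{Vi} G. Viaggi, \emph{Linear volume bounds for drilling and filling}, arXiv:2602.10676.

\end{thebibliography}

\end{document}
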